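\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\lk}{lk}

\title{A square-root law for the face numbers of $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Dehn--Sommerville relations, a triangulated closed $3$-manifold with $n$ vertices has fewer than $n^2/2$ tetrahedra. We prove a converse: every closed connected $3$-manifold that can be triangulated with $N$ tetrahedra can be triangulated with $O(\sqrt N)$ vertices, and even with a complete graph. This determines the minimum number of vertices, and the set of $f$-vectors, of every such manifold in terms of its triangulation complexity, up to a universal constant factor. In particular, Walkup's two invariants $\Gamma$ and $\Gamma^*$ are always comparable. It also follows that complexes with $n$ vertices realize $n^{\Theta(n^2)}$ homeomorphism types of $3$-manifolds.
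\end{abstract}

\section{Introduction}\label{sect:intro}

In this paper we determine, up to a universal constant, how many vertices are needed to triangulate a closed $3$-manifold and which $f$-vectors its triangulations can have.

In 1964, Klee \cite{Klee} extended the Dehn--Sommerville relations to manifolds. Sawaske and Xue \cite{SX} extended them to all pure complexes, with correction terms given by the Euler characteristics of links. These relations are the linear part of a larger problem, which is to describe all $f$-vectors of triangulations of a given space. For closed surfaces that problem was solved by Ringel \cite{Ringel} and by Jungerman and Ringel \cite{JR}. With three exceptions, the only further restriction on $f_0\ge4$ is $f_1\le\binom{f_0}{2}$. Thus a surface of genus $g$ needs about $g$ triangles, but only about $\sqrt g$ vertices.

For a closed $3$-manifold $M$ the relations leave two free parameters, $f_0$ and $g_2=f_1-4f_0+10$. Walkup \cite{Walkup} showed that there are two thresholds $\Gamma(M)\le\Gamma^*(M)$. No triangulation has $g_2<\Gamma(M)$, while every pair with $g_2\ge\Gamma^*(M)$ and $f_1\le\binom{f_0}{2}$ occurs. He found all $f$-vectors of four manifolds, and Lutz, Sulanke, and Swartz \cite{LSS} did so for twenty more. The latter authors also deduced from a theorem of Novik and Swartz \cite{NS} that $\binom{f_0-4}{2}\ge10\beta_1(M;\mathbb Z_2)$.

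Let $v(M)$ and $t(M)$ be the minimum numbers of vertices and of tetrahedra in a triangulation of $M$. It is elementary that $\sqrt{2t(M)}\le v(M)\le t(M)$. We know of no earlier general upper bound on $v(M)$ that is sublinear in $t(M)$. We show that the lower bound always has the correct order. Our results are as follows; see Section \ref{sect:prelim} for the notation.
\begin{itemize}
\item Every closed connected $3$-manifold satisfies $v(M)\asymp\sqrt{t(M)}$, see Theorem \ref{thm:main}.

\item If $M\ne S^3$, then $\Gamma(M)\asymp\Gamma^*(M)\asymp t(M)\asymp v(M)^2$, see Theorem \ref{thm:fvectors}. Hence a single number governs the whole set of $f$-vectors of $M$, up to a constant factor.

\item A triangulation with the fewest vertices minimizes all other face numbers up to a constant factor, see Corollary \ref{cor:minimal}.

\item The number of closed connected $3$-manifolds that can be triangulated with at most $n$ vertices is $n^{\Theta(n^2)}$, see Corollary \ref{cor:count}. We also find the order of $v(M)$ for all lens spaces and for the finite covers of a hyperbolic manifold, see Examples \ref{ex:lens} and \ref{ex:hyp}.
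\end{itemize}
The constants that our proofs produce are very large, and we obtain no exact values.

The closest earlier result is that of Newman \cite{Newman}. He reduces the number of vertices of a complex of bounded degree by coloring it with the Lov\'asz Local Lemma and identifying vertices of the same color. This preserves torsion in homology, but not the homotopy type. We also identify vertices, but each of our identifications is an edge contraction that preserves the manifold. For this the colors have to increase along prescribed paths. We find such colorings by the scheduling method of Leighton, Maggs, and Rao \cite{LMR}, in the form given to it by Rothvo\ss{} \cite{Rothvoss}.

The paper is organized as follows. Section \ref{sect:prelim} collects definitions and the results that we quote. Section \ref{sect:schedule} proves the coloring statement, and Section \ref{sect:vertices} constructs triangulations with few vertices. Section \ref{sect:fvectors} treats $f$-vectors, gives applications, and lists some open problems.

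\section{Preliminaries}\label{sect:prelim}

\subsection{Triangulations and face numbers}

Throughout, $M$ is a closed connected $3$-manifold, orientable or not. A \textbf{triangulation} of $M$ is a finite simplicial complex $\Delta$ whose realization is homeomorphic to $M$. We write $f_i$ for the number of $i$-dimensional faces, $\lk F$ for the link of a face $F$, and $*$ for the join. The symbols $O(\cdot)$ and $\asymp$ and the word ``bounded'' refer to absolute constants, unless we say otherwise.

For a triangulation of $M$ the Dehn--Sommerville relations read
\begin{equation}\label{eq:DS}
f_2=2(f_1-f_0),\qquad f_3=f_1-f_0 .
\end{equation}
The inequality $f_1\le\binom{f_0}2$ is equivalent to $g_2\le\binom{f_0-4}{2}$. If equality holds, $\Delta$ is called \textbf{neighborly}.

\begin{definition}
The number $\Gamma(M)$ is the minimum of $g_2$ over all triangulations of $M$. The number $\Gamma^*(M)$ is the least integer such that every pair $(n,g)$ with $n\ge5$ and $\Gamma^*(M)\le g\le\binom{n-4}2$ equals $(f_0,g_2)$ for some triangulation of $M$.
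\end{definition}

\begin{rem}\label{rem:complexity}
The \textbf{triangulation complexity} of $M$ is the least number of tetrahedra from which $M$ can be obtained by gluing faces in pairs. Two barycentric subdivisions turn such a gluing into a simplicial complex. Hence the triangulation complexity lies between $t(M)/576$ and $t(M)$.
\end{rem}

\subsection{Local moves}

Besides stellar subdivisions, we use three operations that preserve the homeomorphism type.

Let $\gamma$ be a cycle in the link of a vertex $y$. It divides this link into two discs $E$ and $E'$. Let $P$ be a path on new vertices, with ends $p$ and $p'$. To \textbf{split} $y$ along $\gamma$ into $P$ is to replace the star of $y$ by
\[
(p*E)\cup(P*\gamma)\cup(p'*E').
\]
If $P$ is not mentioned, it is a single edge.

If the link of a triangle $F$ consists of two nonadjacent vertices $a,b$, then the \textbf{$2$--$3$ move} at $F$ replaces the two tetrahedra containing $F$ by $ab*\partial F$. It creates the edge $ab$ and removes no edge.

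The third operation is the \textbf{contraction} of an edge, which identifies its two ends.

\begin{theorem}[Dey--Edelsbrunner--Guha--Nekhayev \cite{DEGN}]\label{thm:link}
If an edge $ab$ of a triangulation of $M$ satisfies $\lk a\cap\lk b=\lk ab$, then contracting it gives a triangulation of $M$.
\end{theorem}

We obtain long cycles from the next theorem. It applies in particular to the barycentric subdivision of any triangulated $2$-sphere.

\begin{theorem}[Whitney \cite{Whitney}]\label{thm:Whitney}
A triangulated $2$-sphere in which every $3$-cycle bounds a triangle has a Hamiltonian cycle.
\end{theorem}

\subsection{Probabilistic tools}

These are needed only in Section \ref{sect:schedule}. If $Y$ is a sum of independent random variables with values in $[0,\delta]$ and $\mathbb E Y\le\mu$, then Bernstein's inequality gives
\begin{equation}\label{eq:Bernstein}
\Pr(Y>\mathbb EY+\lambda)\le\exp\left(-\frac{\lambda^2}{2\delta(\mu+\lambda)}\right)\qquad\text{for }\lambda>0.
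\end{equation}
We use the Lov\'asz Local Lemma \cite[Ch.~5]{AS} in the following form. Suppose that each of finitely many events has probability at most $p$ and is determined by some members of a family of independent variables. Suppose also that each event shares variables with at most $k$ events, itself included. If $epk\le1$, then with positive probability none of the events occurs.

\section{Increasing colorings}\label{sect:schedule}

The goal of this section is the following proposition. It colors a graph with about $L^2$ edges by about $L$ colors, so that each pair of colors is used a bounded number of times and the colors increase along given sequences.

\begin{proposition}\label{prop:schedule}
For all positive integers $A$ and $D$ there is a constant $C$ with the following property. Let $H$ be a graph of maximum degree at most $D$ whose vertex set is partitioned into independent sets $H_1,\dots,H_A$. Suppose that each $H_\alpha$ is partitioned into at most $L$ sequences, each with at most $L$ terms. Then there is a map $\tau:V(H)\to\{1,\dots,5L\}$ such that
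\begin{enumerate}
\item[(a)] from each term of a sequence to the next, $\tau$ increases by $1$, $2$, or $3$;
\item[(b)] for all $\alpha\ne\beta$ and all $a,b$, at most $C$ edges join $H_\alpha\cap\tau^{-1}(a)$ to $H_\beta\cap\tau^{-1}(b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
As in \cite{Rothvoss}, we use random delays at doubly exponential scales and fix them from the coarsest scale to the finest. Let $K_j=2^{2^j}$, and let $j_0\ge1$ be large in terms of $A$ and $D$. If $L\le K_{j_0}$, number each sequence consecutively and take $C$ large. Otherwise let $J$ be minimal with $K_J\ge L$.

For each sequence we take the following independent uniform random variables.
\begin{itemize}
\item At level $J+1$ there is one variable $\eta\in\{1,\dots,L\}$.
\item At each level $j$ with $j_0\le j\le J$ there are variables $\xi_j(kK_j)\in\{0,\dots,K_{j-1}-1\}$, for $0\le k\le\lceil L/K_j\rceil$.
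\end{itemize}
Extend $\xi_j$ by linear interpolation. Number the terms of the sequence by $i=0,1,\dots$, and give the $i$-th term the value
\[
\tau=\Big\lfloor \eta+2i+\sum_{j=j_0}^J\xi_j(i)\Big\rfloor .
\]
The slope of $\xi_j$ is at most $1/K_{j-1}$ in absolute value, and these bounds add up to less than $1$. Hence (a) always holds. Also $1\le\tau\le3L+2K_{J-1}\le5L$.

We say that the $i$-th term is \textbf{attached} to $\eta$ and to the variables $\xi_j(kK_j)$ with $k-\lfloor i/K_j\rfloor\in\{0,1\}$. Divide the variables into \textbf{batches} according to their level, the set $H_\alpha$ to which their sequence belongs, and, below level $J+1$, the parity of $k$. Each vertex of $H_\alpha$ is attached to exactly one variable in each batch of $H_\alpha$.

A \textbf{cell} is a pair $\{(\alpha,a),(\beta,b)\}$ with $\alpha\ne\beta$. Its \textbf{load} is the expected number of edges counted in (b), conditional on the variables fixed so far. Initially each edge falls in a given cell with probability at most $L^{-2}$, so all loads are at most $D$. We fix the batches of levels $J+1,J,\dots,j_0+1$, in this order and one at a time, keeping all loads at most $D+1$.

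Consider a batch of $H_\alpha$ at level $j+1$, and put $W=K_{j-1}$. We claim that it can be fixed so that no load grows by more than $W^{-1/4}$. Only the cells that involve $\alpha$ are affected. The new load of such a cell is
\[
Y=\sum_{\substack{uv\in E(H)\\ u\in H_\alpha,\ v\in H_\beta}}\Pr(\tau(u)=a)\Pr(\tau(v)=b),
\]
where the probabilities are conditional on the batch and on everything fixed before it. Grouping the summands by the variable to which $u$ is attached writes $Y$ as a sum of independent random variables. The mean of $Y$ is the old load.

Level $j$ is still random, and one of its variables enters $\tau(v)$ with a coefficient of at least $1/2$. Hence $\Pr(\tau(v)=b)\le2/W$. By (a), the probabilities $\Pr(\tau(u)=a)$ add up to at most $1$ over any sequence. So each group contributes at most $2D/W$, and \eqref{eq:Bernstein} gives
\begin{equation}\label{eq:tail}
\Pr\big(Y>\mathbb EY+W^{-1/4}\big)\le\exp\left(-\frac{W^{1/2}}{4D(D+2)}\right).
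\end{equation}

Next we count dependencies. The ends of an edge are attached to at most four variables of each level. Before the batch is fixed, the unfixed ones among these have at most $(K_jK_{j-1}\cdots K_0)^4\le W^{16}$ joint outcomes. Thus an edge can still fall in at most $W^{16}$ cells, and in each of them with probability at least $W^{-16}$. It follows that at most $(D+1)W^{16}$ edges can still fall in a given cell, so $Y$ depends on at most that many variables. Each variable of the batch has at most $2K_{j+1}=2W^4$ vertices attached to it, and therefore affects at most $2DW^{20}$ cells.

Each event in \eqref{eq:tail} thus shares variables with at most $2D(D+1)W^{36}$ such events. For large $j_0$ the Local Lemma proves the claim. The total growth of a load is at most $2A\sum_{j\ge j_0}K_{j-1}^{-1/4}\le1$, as required.

Finally, set all variables of level $j_0$ to zero. Each edge now lies in a cell in which it previously had probability at least $K_{j_0-1}^{-4}$ of falling. So (b) holds with $C=(D+1)K_{j_0-1}^4$.
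\end{proof}

\section{Triangulations with few vertices}\label{sect:vertices}

The main result of this section is the following. A set of vertices is \textbf{dominating} if every other vertex has a neighbor in it. The dominating set will be used in Section \ref{sect:fvectors}.

\begin{theorem}\label{thm:main}
If $M$ has a triangulation with $N$ tetrahedra, then it has a triangulation with $O(\sqrt N)$ vertices. The latter can be chosen to have a connected dominating set of bounded size. In particular, $v(M)\asymp\sqrt{t(M)}$.
\end{theorem}

The plan is to remove a ball from $M$ so that all vertices lie on one cycle in its boundary, and to cut this cycle into about $\sqrt N$ rows. We refill the ball so that it contains a bounded number of paths of length $O(\sqrt N)$, each of which runs alongside every row. Then we contract every vertex of every row onto one of these paths.

\subsection{Removing a ball}

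\begin{lemma}\label{lem:ball}
The complement of an open ball in $M$ has a triangulation $X$ with $O(N)$ vertices and bounded vertex degrees, such that some cycle $Z$ in $\partial X$ passes through all vertices of $X$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the given triangulation, and consider the cell decomposition dual to its barycentric subdivision. It has $24N$ vertices and one $3$-cell for each nonempty face of $\Delta$. Two cells that meet do so in a common face. Each vertex lies in four $3$-cells, one for a face of each dimension. The cell of a tetrahedron is a truncated octahedron, and the cell of a triangle is a hexagonal prism. The cell of an edge is a prism over a polygon, whose two bases lie in the cells of the ends of the edge.

The cells of the vertices and edges of a spanning tree of $\Delta$ form a regular neighborhood of that tree, which is a ball. Let $X$ be the union of the other cells. All $24N$ vertices lie on $\partial X$. Cut each remaining edge cell into triangular prisms, using a zigzag triangulation of its base. Now each vertex lies in a bounded number of cells of $X$, each with at most $24$ vertices. Triangulate $X$ without new vertices by pulling the vertices in some order. The degrees are then bounded.

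Perform stellar subdivisions at all triangles of $\partial X$, and then at all of its old edges. The degrees remain bounded, all vertices remain on the boundary, and the boundary is replaced by its barycentric subdivision. Theorem \ref{thm:Whitney} provides $Z$.
\end{proof}

Let $G$ be the graph of $X$, and let $D$ be an absolute bound on its degrees. The cycle $Z$ divides $\partial X$ into two discs $E^+$ and $E^-$ without interior vertices.

Let $L$ be the least even integer such that $L^2$ is at least the length of $Z$. Thus $L=O(\sqrt N)$. Choose vertices $q_1,\dots,q_L$ in cyclic order on $Z$ so that each arc $Z_r$ from $q_r$ to $q_{r+1}$ has between $1$ and $L$ interior vertices. Here $r$ is taken modulo $L$. The interior vertices of $Z_r$ form \textbf{row $r$}, and we call them \textbf{row vertices}. We always list a row as $x_1,\dots,x_\ell$, starting from the end of $Z_r$ that has an odd index.

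Let $W$ be the disc with boundary $Z$ and new interior vertices $o,u_1,\dots,u_L$ that is formed by
\[
u_r*Z_r,\qquad \{u_{r-1},u_r,q_r\},\qquad\{o,u_{r-1},u_r\}\qquad(1\le r\le L).
\]

\begin{lemma}\label{lem:outer}
For $E=E^+$ or $E^-$, the sphere $E\cup W$ bounds a triangulated ball with at most $3L$ interior vertices, in which every interior face contains an interior vertex. Each interior vertex is adjacent to $o$ and has neighbors in at most three rows. Each row vertex is adjacent to at most $D$ interior vertices.
\end{lemma}

\begin{proof}
Let \textbf{block} $r$ consist of $q_r$ and row $r$. The triangles of $E$ that meet three blocks become triangles with disjoint interiors in an $L$-gon when the blocks are contracted. So there are at most $L-2$ of them. Cut $E$ along those of their edges that are chords of $Z$.

Each of the resulting regions meets at most three blocks. Indeed, suppose that no triangle of a region meets three blocks. Two of its triangles that share a chord with ends in different blocks meet the same two blocks. A chord with both ends in one block has only vertices of that block on one of its sides. Hence the region meets at most two blocks.

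To a cutting chord $ab$, with $a$ in block $r$ and $b$ in block $r'$, associate the cycle $o,u_r,a,b,u_{r'}$. Any two of these cycles intersect in $o$ or in a path through $o$. Hence, in any $2$-sphere containing both, each lies in one of the two closed discs bounded by the other. We can therefore start from the cone over $E\cup W$ and split along these cycles in turn, each time at the interior vertex whose link contains the two triangles of $E$ at the chord. Each split separates the two sides of its chord.

In the end there is one interior vertex for each region. It is adjacent to $o$, and its neighbors on $Z$ are the vertices of that region. The assertions follow.
\end{proof}

\subsection{Assigning targets}

Since $G$ has bounded degree, we can partition the row vertices into a bounded number of \textbf{families}, indexed by $\alpha\in\{1,\dots,A\}$, so that
\begin{enumerate}
\item[(F1)] distinct vertices in one family are at distance more than $5$ in $G$;
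\item[(F2)] all vertices $x_i$ in family $\alpha$ have the same index $i$ modulo $3$, denoted $\kappa(\alpha)$.
\end{enumerate}

Let $H$ be the graph on all pairs $(\alpha,x)$, where $1\le\alpha\le A$ and $x$ is any row vertex. Join $(\alpha,x)$ to $(\beta,y)$ if $\alpha\neq\beta$ and $x,y$ are equal or adjacent in $G$. The rows divide the pairs with a given $\alpha$ into sequences. Apply Proposition \ref{prop:schedule}, and write $\tau_\alpha(x)$ for the value at $(\alpha,x)$.

Put $B=9(D+1)$. A vertex $x$ of family $\alpha$ \textbf{sees} a pair $(\beta,b)$, where $\beta\ne\alpha$, if $|b-\tau_\beta(y)|\le B$ for some row vertex $y$ that is equal or adjacent to $x$ in $G$. Two distinct vertices $x,x'$ of family $\alpha$ \textbf{conflict} if $\tau_\alpha(x)=\tau_\alpha(x')$ and at least one of the following holds:
\begin{itemize}
\item they see a common pair;
\item they are adjacent to a common interior vertex of one of the two balls in Lemma \ref{lem:outer}.
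\end{itemize}

Each $x$ is in a bounded number of conflicts. For the first kind, $x$ sees a bounded number of pairs, and Proposition \ref{prop:schedule}(b) bounds the number of $x'$ for each pair. For the second kind, $x'$ lies in one of at most $6D$ rows, and $\tau_\alpha$ is injective on each row. So there are a bounded integer $S$ and numbers $s(x)\in\{1,\dots,S-1\}$ that differ on conflicting vertices.

For each $\alpha$ take a path $P_\alpha$ on new vertices, numbered $0,1,\dots,Q$, where $Q=2S(5L+1)$. Denote its ends $0$ and $Q$ by $p_\alpha$ and $p'_\alpha$. The \textbf{target} of a vertex $x$ of family $\alpha$ is
\[
c(x)=2S\tau_\alpha(x)+2s(x)\in P_\alpha .
\]
Targets are even. Conflicting vertices have different targets, and so do distinct vertices of one row.

\subsection{Refilling the ball}

Take copies $W_0,\dots,W_A$ of $W$ that share only $Z$, with interior vertices $o^\alpha$ and $u_r^\alpha$. Fill $E^+\cup W_0$ and $W_A\cup E^-$ by Lemma \ref{lem:outer}, and call the interior vertices of these two balls \textbf{outer}. For $1\le\alpha\le A$, fill $W_{\alpha-1}\cup W_\alpha$ by a cone. Together these pieces form a ball with boundary $\partial X$, so adding $X$ gives a triangulation of $M$. We now modify each of the $A$ cones.

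Fix $\alpha$, and write $u_r=u_r^{\alpha-1}$ and $u'_r=u_r^\alpha$. Pick a vertex $a_r$ in each row. Since $L$ is even,
\[
u'_1,a_1,u_1,\ u_2,a_2,u'_2,\ u'_3,a_3,u_3,\ \dots,\ u_L,a_L,u'_L
\]
is a cycle in $W_{\alpha-1}\cup W_\alpha$. One of its sides contains $o^{\alpha-1}$ and the $q_r$ with $r$ odd. The other contains $o^\alpha$ and the $q_r$ with $r$ even. Split the apex of the cone along this cycle into $P_\alpha$, with $p_\alpha$ on the first side.

Consider row $r$. Let $q$ and $q'$ be the ends of $Z_r$ with odd and even index. The tetrahedra of the modified cone that meet this row form the suspension, with apexes $u_r$ and $u_r'$, of a disc. The boundary of that disc consists of $Z_r$, $P_\alpha$, and the edges $qp_\alpha$ and $q'p'_\alpha$. We replace it by another disc with the same boundary.

Take new vertices $x_0$ and $x_{\ell+1}$, depending on $\alpha$ and $r$, and call them \textbf{end vertices}. We will choose integers
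\[
0=e_{-1}<e_0\le e_1\le\dots\le e_\ell<e_{\ell+1}=Q .
\]
Let $I_\alpha(x_i)$ be the subpath $[e_{i-1},e_i]$ of $P_\alpha$. The new disc consists of
\[
x_i*I_\alpha(x_i)\quad(0\le i\le\ell+1),\qquad\{x_i,x_{i+1},e_i\}\quad(0\le i\le\ell),
\]
and the four triangles $\{q,p_\alpha,x_0\}$, $\{q,x_0,x_1\}$, $\{q',p'_\alpha,x_{\ell+1}\}$, $\{q',x_\ell,x_{\ell+1}\}$. Each of its interior edges contains an end vertex or joins row $r$ to $P_\alpha$. Such edges occur nowhere outside the suspension, so the replacement gives a simplicial complex.

To choose the $e_i$, call an index $j\in\{0,\dots,\ell-1\}$ \textbf{active} in the following two cases: $j=0$; or $j\ge1$, $j+1\equiv\kappa(\alpha)\pmod 3$, and $x_j$ has no neighbor in family $\alpha$ except possibly $x_{j+1}$. For $0\le j\le\ell$ put
\[
e_j=\begin{cases}
c(x_{j+1})&\text{if $j$ is active and $x_{j+1}$ is in family $\alpha$},\\
2S\tau_\alpha(x_{j+1})+1&\text{if $j$ is active and $x_{j+1}$ is not in family $\alpha$},\\
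\text{the least odd integer}\ge e_{j-1}&\text{if $j$ is not active.}
\end{cases}
\]
This sequence is nondecreasing by Proposition \ref{prop:schedule}(a). Make these replacements for all $\alpha$ and $r$, and call the resulting triangulation $\Sigma$.

\begin{lemma}\label{lem:intervals}
Let $x=x_i$ be a row vertex.
\begin{enumerate}
\item[(1)] If $x$ is in family $\alpha$, then $I_\alpha(x)=[c(x),c(x)+1]$.
\item[(2)] If $x$ is in family $\beta\ne\alpha$ and $I_\alpha(x)$ contains an even vertex, then $\kappa(\beta)+1\equiv\kappa(\alpha)\pmod3$, and $x$ has no neighbor in family $\alpha$ except possibly $x_{i+1}$.
\item[(3)] If $x$ is not in family $\alpha$ and $e\in I_\alpha(x)$, then $x$ sees $(\alpha,\lfloor e/2S\rfloor)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ is in family $\alpha$, then $i-1$ is active by (F1) and (F2), while $i$ is not. This gives (1). Otherwise $e_{i-1}$ is odd, so $I_\alpha(x)$ is a single odd vertex unless $i$ is active. This gives (2).

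For (3), consider successive indices $j\in\{1,\dots,\ell-1\}$ with $j+1\equiv\kappa(\alpha)$. If several in a row are inactive, then each of the corresponding $x_j$ has a neighbor in family $\alpha$. By (F1) it is the same neighbor for all of them, so there are at most $D$ such indices in a row. Hence each of $\lfloor e_{i-1}/2S\rfloor$ and $\lfloor e_i/2S\rfloor$ equals $\tau_\alpha(x_k)$ for some $k$ with $|k-i|\le3(D+1)$. By Proposition \ref{prop:schedule}(a), both are within $B$ of $\tau_\alpha(x)$.
\end{proof}

\subsection{Contracting the rows}

Let $\varphi$ send each row vertex to its target and fix all other vertices of $\Sigma$. Suppose that a row vertex $x$, not in family $\beta$, has a neighbor $w$ in $\Sigma$ with $\varphi(w)=e\in P_\beta$. Then $x$ sees $(\beta,\lfloor e/2S\rfloor)$: this holds by definition if $w$ is a row vertex, and by Lemma \ref{lem:intervals}(3) if $w=e$. Since conflicting vertices have different targets, we obtain:
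\begin{enumerate}
\item[$(\star)$] Let $x,x'$ be row vertices with the same target, not in family $\beta$. If they have neighbors whose images $e,e'$ lie in $P_\beta$ and satisfy $\lfloor e/2S\rfloor=\lfloor e'/2S\rfloor$, then $x=x'$.
\end{enumerate}

Now let $x=x_i$ lie in row $r$ and family $\alpha$, and put $c=c(x)$. By Lemma \ref{lem:intervals}(1), $xc$ is an edge of $\Sigma$, and its link is the $4$-cycle
\[
\Lambda=(u_r^{\alpha-1},\ x_{i-1},\ u_r^\alpha,\ c+1).
\]

\begin{lemma}\label{lem:link}\leavevmode
\begin{enumerate}
\item[(1)] Let $w\ne c$ be a neighbor of $x$, and let $w'$ be a neighbor of a vertex $x'\ne x$ with $\varphi(x')=c$. If $\varphi(w)=\varphi(w')$, then $w\in\Lambda$.
\item[(2)] The image $\varphi(\Lambda)$ is an induced $4$-cycle of $\varphi(\Sigma)$ that avoids $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $x'$ is either $c$ or a vertex of family $\alpha$ in a row other than $r$. Suppose first that $w$ lies neither in a row nor on one of the paths. Then $w'=w$, and there are four possibilities.
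\begin{itemize}
\item The vertex $w$ is some $q_k$. It is not adjacent to $c$, and it has only one neighbor in family $\alpha$ by (F1). So this case cannot occur.
\item The vertex $w$ is outer. It is not adjacent to $c$, and two of its neighbors with the same target would conflict. So this case cannot occur either.
\item We have $w=u_r^\beta$. Its row neighbors lie in row $r$, so $x'=c$. Then $\beta\in\{\alpha-1,\alpha\}$ and $w\in\Lambda$.
\item The vertex $w$ is an end vertex. Its only row neighbor is $x$, so $x'=c$, and $w$ belongs to the disc for $\alpha$ and $r$. If $i=\ell$, then $I_\alpha(x_{\ell+1})$ begins at $c+1$. Hence $w=x_0=x_{i-1}\in\Lambda$.
\end{itemize}

Suppose next that $\varphi(w)\in P_\beta$. If $\beta=\alpha$, then $w=c+1$ by (F1) and Lemma \ref{lem:intervals}(1). So let $\beta\ne\alpha$. By $(\star)$ we have $x'=c$. Thus $w'$ is a vertex of family $\beta$ with $c\in I_\alpha(w')$, and Lemma \ref{lem:intervals}(2) gives $\kappa(\beta)+1\equiv\kappa(\alpha)$.

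If $w$ were on $P_\beta$, it would be the even vertex $c(w')$ and would lie in $I_\beta(x)$. This would give $\kappa(\alpha)+1\equiv\kappa(\beta)$ as well, which is impossible modulo $3$. So $w$ is a row vertex. Now $w$ and $w'$ have the same target, and each has a neighbor with image $c$. By $(\star)$, $w=w'$. Lemma \ref{lem:intervals}(2) then shows that $x$ is the successor of $w$ in its row, that is, $w=x_{i-1}$. This proves (1).

For (2), the four images are distinct and differ from $c$, since $x_{i-1}$ is not in family $\alpha$. The vertices $u_r^{\alpha-1}$, $u_r^\alpha$, and $c+1$ are their own only preimages, and the first two are nonadjacent. Suppose that a neighbor $y$ of $c+1$ satisfies $\varphi(y)=\varphi(x_{i-1})$. Then $y=x_{i-1}$: this is clear for $i=1$, and for $i>1$ it follows from $(\star)$ with $e=c$ and $e'=c+1$. But $I_\alpha(x_{i-1})$ ends at $c$, so $x_{i-1}$ is not adjacent to $c+1$.
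\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Contract the row vertices onto their targets one at a time. At any stage the complex is $\psi(\Sigma)$, where $\psi$ agrees with $\varphi$ on some row vertices and fixes all other vertices. Let $x$ be the next vertex, with $c$ and $\Lambda$ as above. By Lemma \ref{lem:link}(1), all common neighbors of $x$ and $c$ in $\psi(\Sigma)$ lie on $\psi(\Lambda)$. By Lemma \ref{lem:link}(2), $\psi(\Lambda)$ is an induced $4$-cycle. Hence
\[
\lk x\cap\lk c\subseteq\psi(\Lambda)\subseteq\lk xc ,
\]
and Theorem \ref{thm:link} applies. It follows that $\varphi(\Sigma)$ triangulates $M$.

Its vertices are the $q_r$, the vertices $o^\alpha$ and $u_r^\alpha$, the outer and end vertices, and the vertices of the paths $P_\alpha$. There are $O(L)=O(\sqrt N)$ of them.

The vertices $o^\alpha$, $u_1^\alpha$, $p_\alpha$, $p'_\alpha$, taken over all $\alpha$, form a connected set of bounded size. It is dominating: the $o^\alpha$ dominate the $u_r^\alpha$ and the outer vertices, $u_1^\alpha$ dominates $P_\alpha$, and the ends of the paths dominate the $q_r$ and the end vertices.

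Finally, \eqref{eq:DS} gives $t(M)\le v(M)^2/2$, so $v(M)\asymp\sqrt{t(M)}$.
\end{proof}

\section{The $f$-vectors of $3$-manifolds}\label{sect:fvectors}

In this section we pass from the number of vertices to the whole set of $f$-vectors.

\begin{theorem}\label{thm:fvectors}
There is an absolute constant $C$ such that every closed connected $3$-manifold $M\ne S^3$ satisfies
\[
\tfrac17\,t(M)\le\Gamma(M)\le\Gamma^*(M)\le C\,t(M).
\]
Thus every triangulation of $M$ has $t(M)/7\le g_2\le\binom{f_0-4}2$, and every pair $(f_0,g_2)$ with $f_0\ge5$ and $Ct(M)\le g_2\le\binom{f_0-4}2$ occurs.
\end{theorem}

The lower bound follows quickly from results in \cite{Walkup,LSS}. The upper bound needs a neighborly triangulation with $O(\sqrt{t(M)})$ vertices, which we construct first.

\subsection{Neighborly triangulations}

Call an edge \textbf{spanning} if its link contains all other vertices. The following operation is due to Walkup \cite{Walkup}; see also \cite{Swartz}. Let $xy$ be a spanning edge of a triangulation with $n$ vertices, and let $P$ be a path with $j$ vertices in its link, where $2\le j\le n-2$. To \textbf{cone} the ball $xy*P$ is to replace it by the cone over its boundary, with a new apex $w$. No edge is lost, and $g_2$ grows by $j-2$. If $j=n-2$, then $w$ is adjacent to all other vertices and $yw$ is a spanning edge, whose link is $P$ closed up by $x$.

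\begin{lemma}\label{lem:spanning}
Suppose that a triangulation $\Delta$ of $M$ has $n$ vertices and a connected dominating set of size $k$. Then $M$ has a triangulation with $O(kn)$ vertices and a spanning edge.
\end{lemma}

\begin{proof}
Each vertex lies in fewer than $2n$ tetrahedra. So fewer than $2kn$ tetrahedra meet the dominating set. They cover all vertices and are connected in the dual graph. Glue copies of them along the triangles of a spanning tree of this part of the dual graph. The result is a stacked ball $K$ with a simplicial map to $\Delta$ that identifies only boundary faces. Choose one preimage in $K$ of each vertex of $\Delta$.

We retriangulate $K$ without changing $\partial K$. Start from a cone $w*\partial K$. Perform stellar subdivisions at the faces $\sigma\cup\{w\}$, first for all triangles $\sigma$ of $\partial K$, then for all edges, and then for all vertices that were not chosen.

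An interior face now consists of a possibly empty face $\rho$ of $\partial K$, the new vertices belonging to a chain of faces that contain $\rho$, and possibly $w$. If it contains $w$, then $\rho$ is empty or a chosen vertex. If not, the chain is nonempty. In either case $\rho$ can be recovered from its image in $\Delta$ and the other vertices of the face. Hence inserting the new triangulation of $K$ into $\Delta$ gives a simplicial complex, which triangulates $M$.

The link of $w$ contains all other vertices and is isomorphic to the barycentric subdivision of $\partial K$. Split $w$ along a Hamiltonian cycle given by Theorem \ref{thm:Whitney}.
\end{proof}

The next lemma adds all missing edges at the cost of only linearly many vertices.

\begin{lemma}\label{lem:neighborly}
If $M$ has a triangulation with $n+2$ vertices and a spanning edge, then it has a neighborly triangulation with $O(n)$ vertices and a spanning edge.
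\end{lemma}

\begin{proof}
We use $2$--$3$ moves in two ways. Let $P$ be a path in the link of an edge $uu'$. Let $T$ be a triangulated polygon bounded by $P$ and one more edge, and suppose that no edge of $T$ outside $P$ is present in the complex. Cutting off the ears of $T$ one by one, by moves at triangles that contain $uu'$, \textbf{inserts} $T$. Afterwards the complex contains $u*T$ and $u'*T$, and in the link of $uu'$ the path $P$ has become a single edge. Next, let $ab$ be a diagonal of $T$ such that the other diagonal of its quadrilateral is absent. The move at $\{u',a,b\}$ creates that diagonal and \textbf{flips} $ab$ in the link of $u'$. Neither operation removes an edge.

Let $xy$ be the spanning edge, with link $a_1,\dots,a_n$, and put $a_0=a_n$, $m=3n$, and $v_{3i}=a_i$. For $1\le i\le n$, subdivide the tetrahedron $\{x,y,a_{i-1},a_i\}$ with a new vertex $v_{3i-2}$, and then subdivide $\{x,y,v_{3i-2},a_i\}$ with a new vertex $v_{3i-1}$. Cone twice to obtain a spanning edge with link $v_1,\dots,v_m,x,y$. Subdivide this edge into a path $u_0,\dots,u_k$ with $k=2n$. Every missing edge now joins two of the $v_i$ or two of the $u_i$.

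Call a pair $(i,j)$ with $1\le i$ and $i+2\le j\le m$ a \textbf{chord}, and identify it with $v_iv_j$. A chord that is already an edge has $i\equiv j\equiv0\pmod 3$, or is of the form $(3h-2,3h)$, or is $(1,m)$.

There are $2n-1$ integers $\sigma\equiv2\pmod3$ with $5\le\sigma\le2m-1$. Assign to each of them its own edge among $u_1u_2,\dots,u_{k-1}u_k$. We use this edge to create all missing chords with $|i+j-\sigma|\le1$.

The chords with sum $\sigma$ are nested, and none of them is present. They cut the polygon under the outermost one into quadrilaterals $v_iv_{i+1}v_jv_{j+1}$ with $i+j=\sigma-1$, and at most one triangle. In each quadrilateral at least one diagonal is absent: if $(i,j)$ is present, it is $(3h-2,3h)$, and then $(3h-1,3h+1)$ is absent. Choose an absent diagonal in each quadrilateral and insert the resulting polygon. Then create by flips those other diagonals that are absent.

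The only chords with sum $\sigma\pm1$ that are not such diagonals are $(1,\sigma)$ and $(\sigma-1-m,m)$. At most one of these two pairs is a chord. If it is absent, we create it by cutting off one more ear in the link of the assigned edge.

After this has been done for all $\sigma$, the $v_i$ are pairwise adjacent. The link of $xy$ still contains the path $u_0,\dots,u_k$. Insert over it the polygon in which $u_0$ is joined to all other vertices. Then, for $i=0,\dots,k-3$ in turn and for $j=i+2,\dots,k-1$ in turn, flip $u_iu_j$ to $u_{i+1}u_{j+1}$ in the link of $y$. This creates all missing edges among the $u_i$, so the triangulation is neighborly.

No move removed a triangle containing $u_0u_1$, and every triangle $\{u_0,u_1,u_j\}$ was created. Hence $u_0u_1$ is a spanning edge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fvectors}]
Theorem \ref{thm:main} and Lemmas \ref{lem:spanning} and \ref{lem:neighborly} give a neighborly triangulation with $n=O(\sqrt{t(M)})$ vertices and a spanning edge. Coning once gives $n+1$ vertices and any value of $g_2$ from $\binom{n-4}2$ to $\binom{n-3}2$. For the largest value the result is again neighborly with a spanning edge, so we can repeat the step. Subdividing a tetrahedron adds a vertex and preserves $g_2$. Therefore $\Gamma^*(M)\le\binom{n-4}2=O(t(M))$.

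For the lower bound we quote two facts from \cite{Walkup} and \cite[Section 4]{LSS}. Let $\Delta$ minimize $g_2$ among the triangulations of its manifold, and suppose that it is not the boundary of the $4$-simplex.
\begin{itemize}
\item If $\Delta$ has no missing facet, that is, no non-face of size four all of whose proper subsets are faces, then $f_1>9f_0/2$.
\item Otherwise $\Delta$ is a connected sum of two $g_2$-minimal triangulations, or is obtained from one by adding a handle. Here $g_2$ is additive under connected sum, and a handle adds $10$.
\end{itemize}
In the first case $f_0<2g_2$, so $f_3=g_2+3f_0-10<7g_2$. Apply the second case repeatedly; this stops because $(g_2,f_0)$ decreases lexicographically. We find that $M$ is a connected sum of $h$ sphere bundles over the circle and of manifolds $M_i$ with $t(M_i)\le7\Gamma(M_i)$, where $\Gamma(M)=10h+\sum_i\Gamma(M_i)$. Both sphere bundles have triangulations with $30$ tetrahedra \cite{Walkup}. Since $M\ne S^3$, there is at least one summand, and $t(M)\le30h+\sum_it(M_i)\le7\Gamma(M)$.
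\end{proof}

\subsection{Consequences}

A triangulation with the fewest vertices has at most $\binom{v(M)}{2}$ edges, and every triangulation has at least $t(M)$ edges. Together with \eqref{eq:DS} and Theorem \ref{thm:main}, this gives the following.

\begin{corollary}\label{cor:minimal}
There is an absolute constant $C$ such that, if $\Delta$ triangulates $M$ with the fewest vertices, then $f_i(\Delta)\le Cf_i(\Delta')$ for all $i$ and all triangulations $\Delta'$ of $M$. Moreover, at least a $1/C$ fraction of the pairs of vertices of $\Delta$ are edges.
\end{corollary}

\begin{example}\label{ex:lens}
Let $0<q<p$ be coprime, and let $[a_0,\dots,a_k]$ be the continued fraction of $p/q$ with positive entries. Lackenby and Purcell \cite{LP} proved that the triangulation complexity of the lens space $L(p,q)$ is comparable to $\sum_i a_i$. By Remark \ref{rem:complexity} and Theorem \ref{thm:main},
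\[
v(L(p,q))\asymp\sqrt{a_0+\dots+a_k}.
\]
For instance, $v(L(p,1))\asymp\sqrt p$. If $q$ and $p$ are consecutive Fibonacci numbers, then $v(L(p,q))\asymp\sqrt{\log p}$. Thus the first homology of a $3$-manifold with $n$ vertices can be cyclic of order $2^{\Omega(n^2)}$, as in Newman's $2$-complexes \cite{Newman}.
\end{example}

\begin{example}\label{ex:hyp}
Let $M$ be hyperbolic, and let $M'$ be a connected $k$-fold cover. Then $t(M')\le k\,t(M)$, and $t(M')$ is at least a constant multiple of the volume of $M'$ \cite[Ch.~6]{Thurston}. Hence $v(M')\asymp\sqrt k$, with constants that depend only on $M$.
\end{example}

Nevo, Santos, and Wilson \cite{NSW} constructed $2^{\Omega(n^2)}$ triangulations of the $3$-sphere with $n$ vertices. For the number of homeomorphism types we obtain the exact order of the exponent.

\begin{corollary}\label{cor:count}
The number of homeomorphism types of closed connected $3$-manifolds with $v(M)\le n$ is $n^{\Theta(n^2)}$. The same is true if only hyperbolic manifolds are counted.
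\end{corollary}

\begin{proof}
A triangulation is a set of fewer than $n^2/2$ quadruples of vertices, which gives the upper bound.

For the lower bound we count covers as in \cite{BGLM}. By \cite{Agol}, there is a closed nonarithmetic hyperbolic $3$-manifold $M$ whose fundamental group maps onto a free group of rank two. This group therefore has at least $(k-1)!$ subgroups of index $k$. By Mostow rigidity, two subgroups that give homeomorphic covers are conjugate in the commensurator of $\pi_1(M)$. By a theorem of Margulis, the commensurator contains $\pi_1(M)$ with some finite index $I$. So at most $Ik$ subgroups give the same manifold, and there are $k^{\Omega(k)}$ homeomorphism types of $k$-fold covers. By Example \ref{ex:hyp} they all have $v\le n$ when $k$ is a small multiple of $n^2$.
\end{proof}

\subsection{Open problems}

For $3$-dimensional pseudomanifolds with isolated singularities, the relations of \cite{SX} again leave only $f_0$ and $f_1$ free. Our argument does not cover singular vertices with large links.

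\begin{question}
Suppose that such a pseudomanifold has $s$ singular points and a triangulation with $N$ tetrahedra. Does it have a triangulation with $O(s+\sqrt N)$ vertices?
\end{question}

In higher dimensions the number of facets is no longer determined by $f_0$ and $f_1$, and the natural comparison is with the number of edges.

\begin{question}
Let $d\ge4$. Does every closed connected $d$-manifold that has a triangulation with $m$ edges have one with at most $C_d\sqrt m$ vertices?
\end{question}

Finally, our proof gives no realistic value for the constant in Theorem \ref{thm:fvectors}.

\begin{question}
What is the limit superior of $\Gamma^*(M)/\Gamma(M)$ as $\Gamma(M)\to\infty$?
\end{question}

\end{document}
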